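# The adelic Mumford–Tate conjecture for Anderson A-motives

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a uniformizable direct sum of pure $A$-motives over a finitely generated field, with reductive Mumford–Tate group $G$. We determine the image of its adelic Galois representation up to finite index. It is the image of a compact open adelic subgroup under an isogeny $G'\to G$. In particular, the image is open if $M$ is Hodge-maximal, as Serre conjectured for motives over number fields. There is no restriction on the rank, the dimension, the root system or the prime $p$.

## 1. Introduction

Let $C$ be a smooth, projective, geometrically connected curve over $\mathbb F_q$, of characteristic $p$, with function field $Q$. Fix a closed point $\infty$. Let $A$ be the ring of functions regular outside $\infty$, and let $\mathbb A$ be the ring of finite adeles of $Q$. Let $K\subset\mathbb C_\infty$ be a finitely generated extension of $Q$.

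Put $A_K=A\otimes_{\mathbb F_q}K$ and $\sigma=\mathrm{id}\otimes\mathrm{Frob}_q$. The inclusion $A\subset K$ defines a point $\theta$ of $\operatorname{Spec}A_K$, with ideal $J$. An *$A$-motive* is a finite projective $A_K$-module $M$ with an isomorphism $\tau:\sigma^*M[J^{-1}]\to M[J^{-1}]$. For purity, uniformizability and realizations we follow [HJ].

If $M$ is uniformizable, its Betti realization $V$ is a fibre functor over $Q$ on the Tannakian category $\langle M\rangle$ that $M$ generates up to isogeny. Let $G$ be the Tannakian group. The Tate modules give a representation
$$\rho=(\rho_v)_v:\mathrm{Gal}_K\to G(\mathbb A).$$
After a finite extension of $K$, the group $G$ is connected. For a direct sum of pure motives it is then the Mumford–Tate (Hodge–Pink) group, by Pink's Hodge conjecture, proved in [HJ]. The elementary divisors of $\tau$ at $\theta$ define a conjugacy class of cocharacters $\mu$ of $G$, the *Hodge cocharacter* (see §7).

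A basic question is how much of an $A$-motive is visible in its realizations at the primes of $A$. For good reduction, Gardeyn and Hartl–Hüsken proved analogues of the theorems on abelian varieties; see [HH]. The global form of the question asks for the image of $\rho$.

**Known results.**

* For Drinfeld modules, Pink [P1] proved openness at any finite set of primes, and Pink–Rütsche [PR] proved adelic openness. Devic–Pink [DP] treated special characteristic, and Duan–Fang [DF] treated products of two Drinfeld modules.
* For general $A$-motives, Stalder [St], following Tamagawa, proved that each $\rho_v$ has Zariski dense image.
* In characteristic $p$, Zariski density does not imply openness. Frantzen [Fr] found non-open images in rank one, and Maurischat [Ma] found thin images in non-reductive groups. In recent work on periods [MN], openness at one prime is a hypothesis.
* Over number fields, adelic openness for maximal motives is a conjecture of Serre [Se, §11]. For abelian varieties, Cadoret–Moonen [CM] deduce its Hodge-maximal form from the Mumford–Tate conjecture.

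**New results.** Isogenies are not assumed to be central or separable. We write $\pi_1(G)$ for the cocharacter lattice modulo the coroot lattice.

**Theorem A.** *Let $M$ be a uniformizable direct sum of pure $A$-motives over $K$, and assume that $G$ is connected and reductive. There are an isogeny $\pi:G'\to G$ of connected reductive $Q$-groups, a finite extension $K'/K$, and a compact open subgroup $U\subset G'(\mathbb A)$ such that*
$$\rho(\mathrm{Gal}_{K'})=\pi(U).$$
*Moreover, $\mu$ lifts to a cocharacter of $G'$ whose Galois conjugates generate $\pi_1(G')$.*

Reductivity holds whenever $M$ is semisimple with separable endomorphism algebra [St, Theorem 1.2]. We do not treat non-reductive $G$.

**Corollary B.** *In the situation of Theorem A:*

1. *The image of $\rho_v$ is open for one $v$ if and only if it is open for all $v$, if and only if $\pi$ is separable.*
2. *The image of $\rho$ is open in $G(\mathbb A)$ if and only if $\pi$ is an isomorphism. This holds if $M$ is Hodge-maximal, meaning that $\mu$ lifts through no nontrivial isogeny.*
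3. *Suppose that every $Q$-simple factor of $G^{\rm ad}$ has a long root $\alpha$ with $p\nmid\langle\alpha,\mu\rangle$. This is automatic if $JM\subset\tau(\sigma^*M)\subset M$. Then $\pi$ is the central isogeny for which $\pi_1(G')\subset\pi_1(G)$ is generated by the Galois conjugates of $\mu$.*

For example, suppose that $G=\mathrm{GL}_r$, that $JM\subset\tau(\sigma^*M)\subset M$, and that $\operatorname{coker}\tau$ has dimension $d$. Then the Galois image is commensurable with
$$\{g\in \mathrm{GL}_r(\hat A):\det g\in(\hat A^\times)^d\}.$$
The case $d=1$ gives the adelic theorem of [PR].

**Method.** In §3 a degree bound makes Zariski density uniform modulo almost all primes. It uses the fact that Frobenius multiplies degrees by $q$, as in the determinant argument of [HH] and in [P4]. In §4 we show that different places do not interact, by locating the poles of Frobenius traces. In §5 we show that every inseparable obstruction to openness comes from another $A$-motive, so that it can be removed globally. Section 6 treats commutators, following the outline of [P3], [PR] and [DP]. Section 7 treats the abelian part by lifting along a central extension, in the spirit of Wintenberger [W].

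## 2. Preliminaries

"Almost all" means all but finitely many. We use the Chebotarev theorem for schemes of finite type over $\mathbb F_p$, and the following three theorems.

**(Z)** [St, Theorem 1.2]. For every uniformizable $A$-motive over $K$ and every $v$, the image of $\rho_v$ is Zariski dense in its Tannakian group over $Q_v$. In particular that group is smooth, and if connected it is unchanged by finite extensions of $K$.

**(P)** [P2, Theorem 0.2]. Let $F$ be a finite product of local fields and $H$ a fibrewise absolutely simple adjoint $F$-group. Let $\Gamma\subset H(F)$ be compact and Zariski dense in each factor. Then there are a closed semisimple subring $E$ over which $F$ is finite, a fibrewise absolutely simple adjoint $E$-group $H'$, and an isogeny $\varphi:H'_F\to H$ with nowhere vanishing derivative, such that $\Gamma\subset\varphi(H'(E))$ and the closed commutator subgroup of $\Gamma$ is the image of an open subgroup of $\tilde H'(E)$. Here a tilde denotes the simply connected cover.

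**(LP)** [LP, Theorem 0.5]. A simple adjoint group $H$ over $\bar{\mathbb F}_p$ has a representation $R$ with the following property. If $\Gamma\subset H(\bar{\mathbb F}_p)$ is finite and every $\Gamma$-stable subspace of $R$ is $H$-stable, then $(H^\Phi)^{\rm der}\subset\Gamma\subset H^\Phi$ for some Steinberg endomorphism $\Phi$ of $H$.

### Root sums and isogenies

Let $H$ be absolutely simple and adjoint. A *root sum* is the class function whose restriction to a maximal torus is the sum of all roots of one length, viewed as functions. We write $\ell$ for the long root sum. In the simply laced case all roots count as long. We also use the class function $\delta=\prod_\alpha(\alpha-1)$. Over a splitting field, these functions are integer combinations of irreducible characters.

For types $B_n,C_n$ ($n\ge2$) and $F_4$ with $p=2$, and for $G_2$ with $p=3$, there is a canonical *special isogeny* $\psi:H\to H^*$ onto an adjoint group with the dual root system. It pulls long roots back to $p$ times short roots, and short roots back to long roots. In all other cases put $H^*=H$ and $\psi=\mathrm{id}$.

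Up to isomorphisms, every isogeny of absolutely simple adjoint groups is composed of Frobenius isogenies and at most one special isogeny. Two special isogenies compose to Frobenius [P2, §1]. So every such isogeny $\vartheta$ satisfies
$$\ell\circ\vartheta=t^{p^m}\quad\text{for a root sum }t\text{ and some }m\geq 0.\tag{1}$$
If $t=\ell$, then $\vartheta$ is the $p^m$-Frobenius up to isomorphism.

### Notation

Write $G^{\rm ad}=\prod_i\operatorname{Res}_{F_i/Q}H_i$, with $F_i/Q$ finite separable and $H_i$ absolutely simple. Put $\tilde G=\prod_i\operatorname{Res}_{F_i/Q}\tilde H_i$. Let $B_i$ be the integral closure of $A$ in $F_i$. A *prime* $w$ is a maximal ideal of some $B_i$. We omit $i$ when it is clear.

Write $O_w=k_w[[\varpi]]\subset F_w$. The image $\Gamma_w$ of $\rho_w:\mathrm{Gal}_K\to H(F_w)$ is Zariski dense. For almost all $w$, the group $H$ has a semisimple model over $O_w$, isomorphic to the constant extension of its special fibre, and $\Gamma_w\subset H(O_w)$. Let $\bar\Gamma_w$ be the reduction of $\Gamma_w$. For almost all $w$, the group $\tilde H(k_w)$ is perfect, and its image $\Pi_w$ in $H(k_w)$ is simple.

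The commutator map lifts to $G^{\rm ad}\times G^{\rm ad}\to\tilde G$. Let $\Delta\subset\tilde G(\mathbb A)$ be the closed subgroup generated by lifted commutators of Galois elements. It is compact, because $\tilde G\to G^{\rm ad}$ is finite. Its projections are denoted $\Delta_w$ and $\Delta_\Sigma$.

The Lang–Weil estimates give the following density property.

**(D)** Fix an affine embedding of $\tilde H$ and a degree bound. For almost all $w$, no nonzero function on $\tilde H_{\bar k_w}$ within that bound vanishes on $\tilde H(k_w)$. In particular, in any fixed representation, $\tilde H(k_w)$ and $\tilde H(\bar k_w)$ span the same algebra for almost all $w$.

### Frobenius elements

**Lemma 2.1.** *There is a normal integral $A$-scheme $X$ of finite type, with function field $K$, having the following property. Let $x\in X$ be a closed point over $\mathfrak p_x\subset A$, and let $f$ be $\delta$ or a root sum on $H_i$. Then there is $f(x)\in F_i$ with*
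$$f(\rho_w(\mathrm{Fr}_x))=f(x)\qquad\text{for all }w\nmid\mathfrak p_x .$$
*It is integral at all places not above $\mathfrak p_x$, including those above $\infty$.*

*Proof.* Purity is preserved by tensor products, duals and subquotients. So every $N\in\langle M\rangle$ is a direct sum of pure motives. If $G$ acts on $V(N)$ through a semisimple group, each summand has trivial determinant and hence weight $0$. Then $N$ extends to a vector bundle on $C_K$ on which $\tau$ is an isomorphism away from $\theta$.

Let $F'/F_i$ be a finite extension splitting $H_i$. An irreducible representation of $H_{i,F'}$ is $V(N)$ for such an $N$, equipped with an action of $F'$. Spread out $M$, and the finitely many bundles needed to express $f$, over some $X$.

For $v\neq\mathfrak p_x$, the representation $\rho_v$ is unramified at $x$. The $F'$-linear trace of the geometric Frobenius on $V(N)\otimes Q_v$ is the trace of $\tau^{\deg x}$ on the fibre at $x$. That trace is $\sigma$-invariant, so it lies in $F'$, and it is integral away from $\mathfrak p_x$. Now take integer combinations and use $F'\cap(F_i\otimes Q_v)=F_i$. ∎

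## 3. Reduction modulo almost all primes

**Lemma 3.1.** *Let $B$ be the integral closure of $A$ in a finite extension $F/Q$. Let $N$ be an $A$-motive with a $B$-action, and put $\bar T_w(N)=T_w(N)\otimes_{O_w}\bar k_w$.*

1. *If $\bar T_w(N)$ is a reducible Galois module for infinitely many $w$, then for some finite extension $F'/F$ the motive $N\otimes_BF'$, taken up to isogeny, has a nonzero proper $F'$-stable subobject.*
2. *Let $N_0\subset N$ be a saturated $B$-stable submotive. If $\bar T_w(N_0)$ has a Galois-stable complement for infinitely many $w$, then $N_0\otimes_BF'$ has an $F'$-stable complement for some finite extension $F'/F$.*

*Proof.* Choose a separating transcendence basis $y=(y_1,\dots,y_d)$ of $K/\mathbb F_q$. Regard $N\otimes\operatorname{Frac}(A_K)$ as a vector space over $F(y)$, and fix a basis. Here $\sigma$ fixes $F$ and sends $y_j$ to $y_j^q$.

By separability, $\tau=T\sigma$ for an invertible matrix $T$. A nonzero primitive element of $K/\mathbb F_q(y)$ acts by a matrix $P$. For almost all $w$, these matrices reduce to the corresponding operators on the $\bar k_w(y)$-space $N\otimes_B\bar k_w$.

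By Lang's theorem, Galois-stable subspaces of $\bar T_w(N)$ correspond to subspaces stable under $P$ and $T\sigma$. Take one of dimension $s$, and let $\omega$ be its Plücker vector, normalized to have coprime entries in $\bar k_w[y]$. The entries of $\sigma\omega$ are also coprime, since $\sigma$ is finite and flat.

Let $T'$ be a nonzero scalar multiple of $\bigwedge^sT^{-1}$ with entries in $B[y]$, of degree at most $c$. For almost all $w$, stability gives $T'\omega=f\cdot\sigma\omega$ with $f\ne0$. By coprimality, $f$ is a polynomial. Hence
$$q\deg\omega\le c+\deg\omega .$$
So $\deg\omega\le c$, independently of $w$.

The nonzero polynomial vectors of degree at most $c$ that satisfy the Plücker relations and the two stability conditions form a $B$-scheme of finite type. In case 2, add the open condition that the subspace is complementary to $N_0$.

For some $s$, this scheme has points above infinitely many $w$. By Chevalley's theorem it has a point over a finite extension $F'/F$. The resulting subspace is stable under $F'$, $K$ and $\tau$, so it cuts out the required saturated submotive. ∎

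**Proposition 3.2.** *For almost all $w$ there is a Steinberg endomorphism $\Phi$ of $H_{\bar k_w}$ with $(H^\Phi)^{\rm der}\subset\bar\Gamma_w\subset H^\Phi$.*

*Proof.* Split $H$ over a finite extension. This identifies almost all $H_{\bar k_w}$ with a single split group over $\bar{\mathbb F}_p$. An irreducible representation of that group gives an absolutely irreducible representation of $G$ over the splitting field. By Lemma 3.1(1), $\bar\Gamma_w$ acts irreducibly on it for almost all $w$.

Suppose that for infinitely many $w$, the group $\bar\Gamma_w$ stabilizes a subspace of the representation $R$ of (LP) that is not $H$-stable. Take a nonprincipal ultraproduct. We obtain a subspace of $R$ over an algebraically closed field whose reduced stabilizer $P$ is a proper subgroup of $H$. By Burnside's theorem, $P$ acts irreducibly on every irreducible representation of $H$.

Let $e$ be the number of positive roots of $H$ and $\varrho$ their half-sum. Let $W_n$ be the Frobenius twist of the $n$-th Steinberg module. It has dimension $p^{ne}$. Its highest weight $p(p^n-1)\varrho$ lies in the root lattice, so $W_n$ is a representation of $H$.

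The unipotent radical of $P^\circ$ acts trivially on $W_1$, so $P^\circ$ is reductive. Let $e'$ be its number of positive roots. Its weights in $W_n$ have size $O(p^n)$. Clifford's theorem and Weyl's dimension formula therefore give $p^{ne}=O(p^{ne'})$, so $e'\ge e$.

Thus $P^\circ$ contains two maximal connected unipotent subgroups of $H$ that meet trivially. These generate $H$, a contradiction. Now apply (LP). ∎

## 4. Rigidity of Frobenius traces

We write $\mathrm{Fr}$ for the $p$-th power map of a field.

**Proposition 4.1.** *Let $t,t'$ be root sums on $H_i,H_j$. Let $\iota:F_i\to\Omega$ and $\iota':F_j\to\Omega$ be arbitrary embeddings into an algebraically closed field. Suppose that*
$$\iota(t(x))=\iota'(t'(x))$$
*for all closed points $x$ of a dense open subset of $X$. Then $i=j$, $\iota=\iota'$ and $t=t'$.*

*Proof.* By (Z), the function $t\circ\rho_w$ takes infinitely many values. By Chebotarev, $t(x)$ is therefore transcendental over $\mathbb F_p$ for a set of $x$ of positive lower Dirichlet density.

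It follows that $\iota(F_i)\iota'(F_j)$ is the function field of a smooth projective curve $Z$. The two embeddings of $Q$ give two maps $Z\to C$ over $\mathbb F_p$. Let $\mathcal P$ be the set of primes of $A$ that are the image of one closed point of $Z$ under both maps.

If $t(x)$ is transcendental, then the function $\iota(t(x))=\iota'(t'(x))$ has a pole on $Z$. By Lemma 2.1, both maps send this pole to $\mathfrak p_x$. So $\mathfrak p_x\in\mathcal P$ for a set of $x$ of positive lower density.

We claim that $\iota'|_Q=\mathrm{Fr}^n\circ\iota|_Q$ for some $n\in\mathbb Z$. Suppose not. A prime in $\mathcal P$ of degree $m$ over $\mathbb F_p$ comes from a geometric point of $Z$ at which the two homomorphisms $A\to\bar{\mathbb F}_p$ have the same kernel. They therefore differ by $\mathrm{Fr}^n$ for some $|n|\le m/2$.

Fix finitely many generators of the ring $A$. For each $n\ge0$, some generator $a$ gives a nonzero function $\iota'(a)-\iota(a)^{p^n}$, which has $O(p^n)$ zeros. The case $n<0$ is symmetric. Hence $\mathcal P$ has $O(p^{m/2})$ elements of degree $m$.

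The fibres of $X\to\operatorname{Spec}A$ have dimension at most $\dim X-1$. So only $O(mp^{m(\dim X-1/2)})$ points of $X(\mathbb F_{p^m})$ lie above $\mathcal P$. These points have density zero, a contradiction. This proves the claim.

Put $\iota''=\mathrm{Fr}^{-n}\circ\iota'$. Then $\iota$ and $\iota''$ are $Q$-embeddings into one algebraic closure $\bar Q$, and they index simple factors of $G^{\rm ad}_{\bar Q}$. The root sums on these factors satisfy
$$t_\iota=(t'_{\iota''})^{p^n}$$
on Frobenius elements, where for $n<0$ we move the exponent to the other side. By Chebotarev and (Z), this identity holds on $G^{\rm ad}_{\bar Q}$.

Both sides are nonconstant, so the two factors coincide. Comparing characters of a maximal torus gives $n=0$ and $t=t'$. ∎

**Corollary 4.2.** *For primes $w,w'$ outside a finite set, the following holds. Let $t,t'$ be root sums, and let $\iota,\iota'$ be embeddings of $k_w,k_{w'}$ into $\bar{\mathbb F}_p$. If $\iota(t(x))=\iota'(t'(x))$ whenever $w,w'\nmid\mathfrak p_x$, then $w=w'$, $\iota=\iota'$ and $t=t'$.*

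*Proof.* Otherwise there is a sequence of counterexamples in which both primes leave every finite set. We may assume that $i,j,t,t'$ are constant along it.

A nonprincipal ultraproduct gives embeddings of $F_i$ and $F_j$ as in Proposition 4.1. So $i=j$, $t=t'$, and these embeddings are equal. Since $B_i$ is finitely generated, the two maps $B_i\to\bar{\mathbb F}_p$ agree for some term of the sequence. That term is not a counterexample. ∎

**Corollary 4.3.** *For almost all $w$, the group $\Delta_w$ surjects onto $\tilde H(k_w)$.*

*Proof.* Take $\Phi$ from Proposition 3.2, and write $\ell\circ\Phi=t^{p^m}$ by (1). Then $\ell(x)\equiv t(x)^{p^m}\pmod w$. Corollary 4.2 gives $t=\ell$ and $k_w\subset\mathbb F_{p^m}$.

So $H^\Phi$ is the group of $\mathbb F_{p^m}$-points of a form of $H$. Therefore $|\bar\Gamma_w|\ge c|k_w|^{\dim H}$, with $c>0$ independent of $w$. Thus $\bar\Gamma_w$ has bounded index in $H(k_w)$, and it contains the simple group $\Pi_w$ for almost all $w$. Since $\tilde H(k_w)$ is perfect, the lifted commutators generate it. ∎

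## 5. Inseparable descent

Call $M$ *primitive* if there is no prime $w$ for which $\psi(\Gamma_w)\subset H_0(F_w^p)$, where $H_0$ is a model of $H^*_{F_w}$ over the subfield $F_w^p$.

This condition is unchanged by finite extensions of $K$. Indeed, an element of $H^*(F_w)$ that normalizes a Zariski dense subgroup of $H_0(F_w^p)$ induces an automorphism defined over $F_w^p$. Since $H_0$ is adjoint, the element lies in $H_0(F_w^p)$.

**Proposition 5.1.** *It suffices to prove Theorem A for primitive $M$.*

*Proof.* Suppose that primitivity fails at a prime $w$ of $F=F_i$. Let $N\in\langle M\rangle$ be the motive with $V(N)=\operatorname{Lie}H^*$. It is pure of weight $0$ and has an $F$-action.

Let $N^\flat$ be $N$, regarded as a module through the $p$-th power map
$$A\otimes K^{1/p}\xrightarrow{\ \sim\ }A^p\otimes K\subset A\otimes K .$$
This map commutes with $\sigma$, and the point $\theta$ has only the preimage $\theta$. So $N^\flat$ is an $A$-motive over $K^{1/p}$. It is uniformizable and pure of weight $0$. Its realizations are those of $N$, with $F$ acting through $p$-th powers.

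Let $G^\sharp$ be the group of $M\oplus N^\flat$. Let $H^\flat$ be the image of $G^\sharp_F$ in $\mathrm{GL}_F(V(N^\flat))$. Transport $H^\flat$ along $F\cong F^p$ to a group $H_1$ over $F^p$.

By (Z), at **every** prime $w'$ of $F$, the group $H_1$ becomes the Zariski closure of $\psi(\Gamma_{w'})$ over $F_{w'}^p$. Hence $H_1\subset\operatorname{Res}_{F/F^p}H^*$. At $w$ this closure is $H_0$, so $H_1\otimes_{F^p}F\to H^*$ is an isomorphism.

Thus $H^*$ is the Frobenius twist of $H^\flat$, and the Frobenius isogeny $H^\flat\to H^*$ is compatible with the Galois representations at all primes. By (Z) again,
$$G^\sharp\subset G\times_{\operatorname{Res}_{F/Q}H^*}\operatorname{Res}_{F/Q}H^\flat .$$
So the surjection $G^\sharp\to G$ is a purely inseparable isogeny, and $G^\sharp$ is connected and reductive. Theorem A for $M\oplus N^\flat$ implies it for $M$.

The adjoint factors of $G^\sharp$ are defined over the same fields as those of $G$. The induced isogeny $H_i^\sharp\to H_i$ is not an isomorphism. Indeed, $G_F^\sharp\to H^*$ has zero derivative, whereas the derivative of $\psi$ is nonzero on long root spaces.

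Repeat this construction as long as the motive is not primitive. If the process did not stop, some $H_i$ would receive an infinite chain of nontrivial isogenies, through all of which $\rho_w$ lifts. A composite of $2n$ such isogenies factors through the $p^n$-Frobenius. So
$$\ell(\Gamma_w)\subset\bigcap_nF_w^{p^n}=k_w,$$
contradicting (Z). ∎

**From now on, until §8, we assume that $M$ is primitive.**

**Proposition 5.2.** *For every finite set $\Sigma$ of primes, $\Delta_\Sigma$ is open in $\prod_{w\in\Sigma}\tilde H(F_w)$.*

*Proof.* We may assume that $\Sigma$ contains a prime of each $F_i$. Then $F=\prod_iF_i$ is a dense subring of $F_\Sigma=\prod_{w\in\Sigma}F_w$. Apply (P) to the Galois image, obtaining $(E,H',\varphi)$.

If $\varphi$ were special at some $w$, then $\psi\varphi$ would be a Frobenius isogeny there, contradicting primitivity. So $\varphi$ is an isomorphism. Hence $E$ contains the tuple $(\ell_i(x))_i$ for all $x$ in a dense open subset of $X$.

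The ring $E\cap F$ is closed under inverting the nonzero components of an element. So it is a finite product of fields. By Proposition 4.1, two homomorphisms from $F$ to an algebraically closed field that agree on $E\cap F$ are equal. So $E\cap F$ is a product of subfields over which the $F_i$ are purely inseparable, and it contains $F^{p^n}$ for some $n$.

Taking closures gives $E\supset F_\Sigma^{p^n}$. Therefore $E=\prod_wF_w^{p^{n_w}}$. Primitivity forces every $n_w$ to be $0$, and (P) gives the result. ∎

## 6. Adelic openness of commutators

**Theorem 6.1.** *The group $\Delta$ is open in $\tilde G(\mathbb A)$.*

Throughout this section we discard finitely many primes when needed. Put $k=k_w$, and let $\mathfrak h,\tilde{\mathfrak h}$ be the Lie algebras of $H,\tilde H$ over $k$. The module $\tilde{\mathfrak h}$ is the Weyl module of the highest root. It has a unique simple quotient $\mathfrak l$, and every long root is a weight of $\mathfrak l$.

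**Lemma 6.2.** *For almost all $w$, an additive subgroup of $\tilde{\mathfrak h}$ that is stable under $\tilde H(k)$ and has nonzero image in $\mathfrak l$ equals $\tilde{\mathfrak h}$.*

*Proof.* The module $\tilde{\mathfrak h}\otimes_{\mathbb F_p}\bar k$ is the direct sum of $[k:\mathbb F_p]$ Frobenius twists of $\tilde{\mathfrak h}_{\bar k}$. By (D), each twist has a unique maximal $\tilde H(k)$-submodule, with quotient the corresponding twist of $\mathfrak l$.

These quotients are pairwise non-isomorphic by Steinberg's restriction theorem [Sb]. Indeed, the highest root is a $p$-restricted weight, or, for type $C_n$ with $p=2$, twice such a weight.

The $\bar k$-span of our subgroup has nonzero image in each quotient. So it surjects onto their direct sum, and is therefore everything. ∎

For a subgroup $P\subset\tilde H(O_w)$ and $n\ge1$, let $P^{[n]}\subset\tilde{\mathfrak h}$ be the image modulo $\varpi^{n+1}$ of the elements congruent to $1$ modulo $\varpi^n$. By Lemma 6.2, a closed subgroup $P$ that surjects onto $\tilde H(k)$ equals $\tilde H(O_w)$ as soon as every $P^{[n]}$ has nonzero image in $\mathfrak l$.

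**Proposition 6.3.** *For almost all $w$ we have $\Delta_w=\tilde H(O_w)$.*

*Proof.* Fix a factor $(F,B,H)$. We count type $A_1$ as $C_1$.

**Case I: $p\neq2$, or $H$ is not of type $C_n$.**

No root is divisible by $p$ in the weight lattice. So $\ell$ has nonzero differential on $\tilde H$. By Proposition 5.2 at one prime $w_0$, the set where $\delta\ne0$ and $\ell\notin F_{w_0}^p$ is a nonempty open subset of $\Gamma_{w_0}$. By Chebotarev, there is an $x$ with $\delta(x)\ne0$ and $\ell(x)\notin F^p$.

For almost all $w$, the element $\delta(x)$ is a unit at $w$, and the differential $d\ell(x)$ does not vanish at $w$. Put $\gamma=\rho_w(\mathrm{Fr}_x)$. Its reduction $\bar\gamma$ is regular semisimple, of some order $m$ prime to $p$. Let $\mathfrak t\subset\mathfrak h$ be the Lie algebra of the maximal torus containing $\bar\gamma$.

Modulo $\varpi^2$, the element $\gamma$ is conjugate under $1+\varpi\mathfrak h$ to $(1+\varpi Y)\bar\gamma$ with $Y\in\mathfrak t$. Then
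$$\ell(x)\equiv\sum_{\alpha\text{ long}}\alpha(\bar\gamma)\,(1+\varpi\,d\alpha(Y))\pmod{\varpi^2}.$$
So $d\alpha(Y)\ne0$ for some long root $\alpha$. Put $\eta=\gamma^m\equiv1+\varpi mY$. This element normalizes $\Delta_w$.

The class of $[\eta,g]$ modulo $\varpi^2$ defines a morphism $\tilde H_k\to\tilde{\mathfrak h}$ of bounded degree. Its composite with $\tilde{\mathfrak h}\to\mathfrak l$ is nonzero on the root group of $\alpha$. By (D) and Corollary 4.3, $\Delta_w^{[1]}$ has nonzero image in $\mathfrak l$.

For $n\ge1$, commutation with $\eta$ maps $\Delta_w^{[n]}$ to $\Delta_w^{[n+1]}$ by the action of $mY$. This action is nonzero on $\mathfrak l$. Lemma 6.2 and induction complete Case I.

**Case II: $p=2$ and $H$ has type $C_n$, $n\geq1$.**

Here $\tilde H=\mathrm{Sp}_{2n}$ over $O_w$, and $H^*$ is split adjoint of type $B_n$. The map $\tilde H(k)\to H^*(k)$ is bijective. The map $\tilde{\mathfrak h}\to\mathfrak h^*=\operatorname{Lie}H^*_k$ is nonzero exactly on the long root spaces, so it factors through $\mathfrak l$.

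*Step 1: $H^1(H^*(k),\mathfrak h^*)=0$ for large $k$.*

Let $c$ be a cocycle, and let $T$ be a split maximal torus with Lie algebra $\mathfrak t$. Since $|T(k)|$ is odd, we may assume that $c$ vanishes on $T(k)$.

Let $\beta$ be a simple root, with root group $u_\beta$. The value $c(u_\beta(s))$ is fixed by $(\ker\beta)(k)$. So $T(k)$-equivariance gives
$$c(u_\beta(s))=s^{-1}Y_-+Y_0+sY_+\qquad(s\ne0),$$
with $Y_-,Y_0,Y_+$ of weights $-\beta,0,\beta$. In the cocycle identity for $u_\beta(s)u_\beta(s')$, the component of weight $-\beta$ gives $Y_-=0$. The component of weight $0$ then gives $Y_0=0$.

The differentials of the simple roots form a basis of $\mathfrak t^\vee$. Subtracting the coboundary of an element of $\mathfrak t$ therefore makes $c$ vanish on all simple root groups. For $|k|>3$ these generate a Sylow $2$-subgroup. Hence $c$ is a coboundary.

*Step 2: for almost all $w$, some $\eta\in\Gamma_w$ satisfies $\psi(\eta)\equiv1+\varpi Y\pmod{\varpi^2}$ with $Y\ne0$.*

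Let $N$ be a motive with $B$-action and $V(N)=\operatorname{Lie}H^*$. Suppose that the assertion fails at $w$. Then $\psi(\Gamma_w)$ modulo $\varpi^2$ is the graph of a cocycle. By Step 1 it is conjugate to the constant group $H^*(k)$. So the map
$$T_w(N)/\varpi^2\to T_w(N)/\varpi\tag{2}$$
has a $k$-linear Galois-equivariant section.

Let $B^2\subset B$ be the subring of squares. Put $N_1=N\otimes_{B^2}B$, with $B$ acting through the second factor. This is an $A$-motive, and (2) is the reduction at $w$ of the multiplication map $N_1\to N$.

Suppose that the assertion fails for infinitely many $w$. By Lemma 3.1(2), the map $N_1\to N$ splits up to isogeny after a finite extension of coefficients.

Fix a prime $w_0$ and an algebraic closure $\Omega$ of $F_{w_0}$. Write $F_{w_0}\otimes_{F_{w_0}^2}\Omega=\Omega[\epsilon]$ with $\epsilon^2=0$. We obtain an $\Omega$-linear, $\Delta_{w_0}$-equivariant section of
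$$V(N)\otimes_F\Omega[\epsilon]\to V(N)\otimes_F\Omega .$$
The group $\Delta_{w_0}$ is open by Proposition 5.2. It is therefore Zariski dense in the smooth connected group $\operatorname{Res}_{F_{w_0}/F_{w_0}^2}\tilde H$.

So the section is equivariant for $\tilde H(\Omega[\epsilon])$, and in particular for $1+\epsilon\operatorname{Lie}\tilde H$. This forces $\operatorname{Lie}\tilde H$ to act trivially on $\operatorname{Lie}H^*$. But long root vectors act nontrivially, a contradiction.

*Step 3: conclusion.*

The module $\mathfrak h^*$ has no nonzero $H^*$-invariants. By (D), the element $Y$ of Step 2 is not fixed by $\tilde H(k)$. So some commutator $[\eta,g]$ with $g\in\Delta_w$ gives an element of $\Delta_w^{[1]}$ that is nonzero in $\mathfrak h^*$, and hence in $\mathfrak l$. Thus $\Delta_w$ surjects onto $\tilde H(O_w/\varpi^2)$.

Now let $T\subset\mathrm{Sp}_{2n}$ be the diagonal torus, with coordinates $e_j$. By Schur–Zassenhaus, we may conjugate $\Delta_w$ so that it contains $T(k)$. Fixed points lift under a coprime action, and the centralizer of $T(k)$ is $T(O_w)$. So there is $\eta'\in\Delta_w\cap T(O_w)$ with $\eta'\equiv1\pmod\varpi$ and $e_1(\eta')\equiv1+\varpi\pmod{\varpi^2}$. For the long root $\alpha=2e_1$ we get $\alpha(\eta')\equiv1+\varpi^2\pmod{\varpi^3}$.

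Suppose that $\Delta_w$ surjects modulo $\varpi^{m+2}$, where $m\ge0$. Choose $g\in\Delta_w$ congruent to $u_\alpha(\varpi^m)$ modulo $\varpi^{m+2}$. Then
$$[\eta',g]\equiv u_\alpha(\varpi^{m+2})\pmod{\varpi^{m+3}}.$$
Lemma 6.2 and induction complete Case II. ∎

*Proof of Theorem 6.1.* Put $U_w=\tilde H(O_w)$, and let $\Sigma_0$ be the finite set of discarded primes.

For $w\notin\Sigma_0$, every proper closed normal subgroup of $U_w$ has trivial image in $\Pi_w$. Indeed, a closed normal subgroup with nontrivial image surjects onto $\tilde H(k)$. Its graded pieces contain $(g-1)\tilde{\mathfrak h}$ for all $g\in\tilde H(k)$, so it is everything by Lemma 6.2.

We show that $U_w\subset\Delta$ for almost all $w$. Suppose that $w\notin\Sigma_0$ and $\Delta\cap U_w\ne U_w$. This intersection is normal in $U_w$, so the surjection $\Delta\to\Pi_w$ kills it. By compactness, this surjection factors through the projection to finitely many other primes.

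It then factors through a single $\Delta_{w'}$ with $w'\ne w$. Otherwise the kernels of these finitely many projections would all surject onto the simple group $\Pi_w$. So would their iterated commutator, which lies in their intersection.

For $w'\in\Sigma_0$, the group $\Delta_{w'}$ is virtually pro-$p$, so its nonabelian simple quotients have bounded order. After excluding finitely many $w$, we therefore have $w'\notin\Sigma_0$. We obtain an isomorphism $\Pi_{w'}\to\Pi_w$ compatible with the maps from $\Delta$.

An isomorphism between sufficiently large finite simple groups of Lie type in characteristic $p$ is induced by an isogeny $\vartheta$ of the adjoint groups over $\bar{\mathbb F}_p$ [GLS, §§2.2, 2.5]. Thus $\vartheta\bar\rho_{w'}=\bar\rho_w$ on the closed commutator subgroup of $\mathrm{Gal}_K$.

For any $\gamma\in\mathrm{Gal}_K$, the element $\bar\rho_w(\gamma)^{-1}\vartheta\bar\rho_{w'}(\gamma)$ then centralizes $\Pi_w$. It is trivial by (D). By (1), the reduction of $\ell(x)$ at $w$ equals the reduction of $t(x)^{p^m}$ at $w'$ whenever $w,w'\nmid\mathfrak p_x$. This contradicts Corollary 4.2.

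Hence $\Delta=\Delta_\Sigma\times\prod_{w\notin\Sigma}U_w$ for some finite set $\Sigma$. Proposition 5.2 completes the proof. ∎

## 7. The abelian part

Let $\bar K\subset\mathbb C_\infty$ be the algebraic closure of $K$. Put $\mathrm{Gal}^{\rm geo}=\mathrm{Gal}_{K\bar{\mathbb F}_q}$, and let $\mathcal K$ be the function field of $C_{\bar K}$. Call a point of $C(\bar K)$ *constant* if it lies in $C(\bar{\mathbb F}_q)$.

Write the adele ring of $\operatorname{Spec}A_{\bar K}$ as $\mathcal R=\mathcal R_c\times\mathcal R_n$, the constant and nonconstant parts. Then $\mathcal R_c^\sigma=\mathbb A$. The ring $\mathcal O\subset\mathcal R_n$ of integral adeles is a $Q$-algebra. For a $Q$-group $P$, we regard $P(\mathcal O)$ as a subgroup of $P(\mathcal R)$ with trivial constant component.

Fix a finite Galois extension $L\subset\bar K$ of $Q$ that splits $G$, and a uniformizer $z$ at $\theta$. By Hensel's lemma, $L$ embeds in the completed local ring at $\theta$. So a cocharacter $\lambda$ of $P_L$ gives an element $\lambda(z)\in P(\mathcal R)$, trivial away from $\theta$.

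A *datum of type $\lambda$* for $P$ is a pair $(b,g)\in P(\mathcal K)\times P(\mathcal R)$ with
$$g^{-1}b\,\sigma(g)\in P(\mathcal O)\,\lambda(z)\,P(\mathcal O).$$
Then $b\,\sigma(g_c)=g_c$. So $\gamma\mapsto g_c^{-1}\gamma(g_c)$ is a continuous homomorphism into $P(\mathbb A)$, defined on the open subgroup of $\mathrm{Gal}_K$ that fixes $b$.

**The datum of $M$.** Compare $V$ with the fibre functor $N\mapsto N\otimes_{A_K}(Q\otimes\bar K)$. This gives a $G$-torsor over $Q\otimes\bar K$. It is trivial over $\mathcal K$, because $H^1$ of a connected reductive group over a $C_1$ field vanishes [BS, 8.6]. It is also trivial over each completed local ring.

A generic trivialization writes $\tau=b\sigma$. Local trivializations give $g_n$, and the comparison of $V$ with the Tate modules gives $g_c$. The Cartan decomposition at $\theta$ shows that $(b,g)$ is a datum. Its type is, by definition, the Hodge cocharacter $\mu$, whose conjugacy class is functorial in $G$. Its representation is $\rho$ on an open subgroup.

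**Lemma 7.1.** *The cocharacter $\mu$ is nontrivial in every nontrivial quotient of $G$.*

*Proof.* Suppose that $\mu$ is trivial in a quotient. Let $N$ correspond to an irreducible representation of that quotient. Then $N$ is pure, and $\tau$ is an isomorphism on all of $\operatorname{Spec}A_K$. Taking degrees on $\det N$ shows that the weight is $0$.

So the Frobenius characteristic polynomials, on a dense open subset of $X$, are integral at every place and lie in $\mathbb F_q[T]$. By (Z) and connectedness, $G$ acts unipotently on $V(N)$, hence trivially. The quotient is thus both unipotent and reductive, so it is trivial. ∎

This proof does not use primitivity.

Put $S=\operatorname{Res}_{L/Q}\mathbb G_m$. The inclusion $L\subset\bar K$ gives a cocharacter $\mu_S$, which generates $X_*(S)$ freely over $\mathbb Z[\mathrm{Gal}(L/Q)]$.

**Lemma 7.2.**

1. *$S(\mathcal R)=S(\mathcal K)\cdot\{s^{-1}\sigma(s):s\in S(\mathcal R)\}\cdot S(\mathcal O)$.*
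2. *For a torus split by $L$, the representation of a datum of trivial type is trivial on an open subgroup of $\mathrm{Gal}^{\rm geo}$.*
3. *There is a datum of type $\mu_S$ for $S$ whose character $\chi$ maps open subgroups of $\mathrm{Gal}^{\rm geo}$ onto open subgroups of $S(\mathbb A)$.*

*Proof.* Let $Y$ be the base change from $\mathbb F_q$ to $\bar K$ of the projective curve with function field $L$. Let $Y^\circ$ be the complement of the points above $\infty$. Then $S(\mathcal R)$ is the idele group of $Y^\circ$, and $\operatorname{Pic}^0(Y)$ surjects onto $\operatorname{Pic}(Y^\circ)$.

(1) By Lang's theorem, $\sigma-1$ is surjective on $\operatorname{Pic}^0(Y)$ and on the unit ideles at constant points. The assertion follows.

(2) Embed the torus in a power of $S$. This reduces us to a datum $(e,g)$ for $S$. For $f\in S(\mathcal K)$, replacing it by $(fe\,\sigma(f)^{-1},fg)$ does not change the character on an open subgroup.

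The class of $g$ in $\operatorname{Pic}(Y^\circ)$ is $\sigma$-invariant. Lift it to $c\in\operatorname{Pic}^0(Y)$. Then $(\sigma-1)c$ is represented by a divisor above $\infty$, so it is defined over $\bar{\mathbb F}_q$. The Lang isogeny is finite, so $c$ is also defined over $\bar{\mathbb F}_q$.

After a replacement as above, $g$ is therefore a unit at all nonconstant points. So $e$ has only constant zeros and poles. It is then a function over $\bar{\mathbb F}_q$ times a locally constant unit, and Lang's theorem removes that unit by a further replacement.

Now $e\,\sigma(g_c)=g_c$ gives successive algebraic equations over $\bar{\mathbb F}_q$ for the Laurent coefficients of $g_c$. So $\mathrm{Gal}^{\rm geo}$ fixes $g_c$.

(3) Choose a place $\infty'$ of $L$ above $\infty$. Take a rank one Drinfeld module for $(L,\infty')$ over $\bar K$, with characteristic map the inclusion. Its motive, restricted to $Y^\circ$, is a line bundle on which $\tau$ has a single simple zero, at the point given by $L\subset\bar K$.

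This yields a datum of type $\mu_S$. Its character is the inverse of the character on torsion points. By explicit class field theory [Ha], that character has open image, and the torsion fields contain only a finite extension of $\mathbb F_q$. Since $K$ is finitely generated, the assertion follows. ∎

*Proof of Theorem A.* Choose a $z$-extension
$$1\to S^m\to G_1\to G\to1,\qquad G_1^{\rm der}=\tilde G .$$
By Hilbert's Theorem 90 and smoothness, $G_1\to G$ is surjective on points over $\mathcal K$, $\mathcal R$ and $\mathcal O$. Lift $b,g,\mu$ to $b_1,g_1,\mu_1$. Then
$$g_1^{-1}b_1\sigma(g_1)\in\zeta\cdot G_1(\mathcal O)\mu_1(z)G_1(\mathcal O)\quad\text{for some }\zeta\in S^m(\mathcal R).$$
By Lemma 7.2(1), we can change the lifts so that $\zeta=1$. After enlarging $K$, this datum gives a lift $\rho_1:\mathrm{Gal}_K\to G_1(\mathbb A)$ of $\rho$.

Let $D=G_1/\tilde G$. Let $\nu:S\to D$ be the homomorphism sending $\mu_S$ to the image of $\mu_1$. Push the datum $(b_1,g_1)$ and the datum of Lemma 7.2(3) to $D$. Their quotient has trivial type. By Lemma 7.2(2), after enlarging $K$ again, $\rho_1$ and $\nu\chi$ agree in $D(\mathbb A)$ on $\mathrm{Gal}^{\rm geo}$. We obtain
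$$\rho_2=(\rho_1,\chi):\mathrm{Gal}^{\rm geo}\to G_2(\mathbb A),\qquad G_2=G_1\times_DS .$$

The group $G_2$ is an extension of $S$ by $\tilde G$. The closed commutator subgroup of $\mathrm{Gal}_K$ lies in $\mathrm{Gal}^{\rm geo}$, and $\rho_2$ maps it onto $\Delta$. The motive is still primitive over the enlarged field, so $\Delta$ is open in $\tilde G(\mathbb A)$ by Theorem 6.1. The image of $\rho_2$ in $S(\mathbb A)$ is also open.

The compact image of $\rho_2$ therefore has finite index in a compact open subgroup of $G_2(\mathbb A)$. Hence it is open.

The map $G_2\to G$ has central kernel. Its image contains $G^{\rm der}$ and $\mu$, so it is surjective by Lemma 7.1. Let $G'$ be the quotient of $G_2$ by the maximal subtorus of this kernel, and let $\pi:G'\to G$ be the induced central isogeny.

The map $G_2\to G'$ is smooth with connected kernel, so it is open on adelic points. Thus
$$\rho(\mathrm{Gal}^{\rm geo})=\pi(U)$$
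for a compact open subgroup $U\subset G'(\mathbb A)$. The cocharacter $(\mu_1,\mu_S)$ lifts $\mu$. Its conjugates generate $\pi_1(G_2)=X_*(S)$, and hence also the quotient $\pi_1(G')$.

It remains to pass from $\mathrm{Gal}^{\rm geo}$ to $\mathrm{Gal}_K$. Let $e$ be the order of $\ker\pi$. The $e$-th power map of $G'$ factors through a morphism of varieties $j:G\to G'$, with $j(1)=1$ and $\pi(j(\gamma))=\gamma^e$.

For $\gamma\in\rho(\mathrm{Gal}_K)$ we have $\gamma^{n!}\to1$. So $j(\gamma^{n!})\in U$ for large $n$, and a power of $\gamma$ lies in $\pi(U)$. The procyclic group $\rho(\mathrm{Gal}_K)/\pi(U)$ is therefore torsion, hence finite. A finite constant field extension makes it trivial. Together with Proposition 5.1, this proves Theorem A. ∎

## 8. Proof of Corollary B

We no longer assume that $M$ is primitive.

(1) If $\pi$ is separable, it is open on $Q_v$-points. If it is not, then $d\pi$ is not surjective, and so $\operatorname{Res}_{Q_v/Q_v^p}\pi$ is not surjective. In that case $\pi(G'(Q_v))$ lies in a proper closed subgroup of the smooth connected group $\operatorname{Res}_{Q_v/Q_v^p}G$, and it has empty interior.

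(2) If the adelic image is open, then $\pi$ is separable by (1). At almost all primes that split its étale kernel, Lang's theorem shows that $\pi(G'(k_v))$ has index $\deg\pi$ in $G(k_v)$. There are infinitely many such primes, so $\deg\pi=1$. The converse is clear. The Hodge-maximal case follows because $\mu$ lifts to $G'$.

(3) Suppose that $\pi$ is not central. Then it induces a nontrivial isogeny on some $Q$-simple adjoint factor. Every long root of that factor pulls back to a multiple of $p$. Since $\mu$ lifts to $G'$, this contradicts the hypothesis. So $\pi$ is central, and Theorem A identifies $\pi_1(G')$.

Finally, suppose that $JM\subset\tau(\sigma^*M)\subset M$. Then the weights of $\mu$ on $V(M)$ lie in $\{0,1\}$, so every $\langle\alpha,\mu\rangle$ lies in $\{0,\pm1\}$. By Lemma 7.1, $\mu$ is nontrivial on each $Q$-simple factor. The long roots span the root space, so one of them has $\langle\alpha,\mu\rangle=\pm1$. ∎

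## References

[BS] A. Borel, T. A. Springer, *Rationality properties of linear algebraic groups II*, Tôhoku Math. J. 20 (1968).

[CM] A. Cadoret, B. Moonen, *Integral and adelic aspects of the Mumford–Tate conjecture*, arXiv:1508.06426.

[DF] L. Duan, J. Fang, *Galois representation of the product of two Drinfeld modules of generic characteristic*, arXiv:2603.27710.

[DP] A. Devic, R. Pink, *Adelic openness for Drinfeld modules in special characteristic*, J. Number Theory 132 (2012).

[Fr] M. Frantzen, *Non-openness of $v$-adic Galois representation for $A$-motives*, arXiv:1910.03037.

[GLS] D. Gorenstein, R. Lyons, R. Solomon, *The Classification of the Finite Simple Groups, Number 3*, AMS, 1998.

[Ha] D. Hayes, *Explicit class field theory in global function fields*, in Studies in Algebra and Number Theory, Academic Press, 1979.

[HH] U. Hartl, S. Hüsken, *A criterion for good reduction of Drinfeld modules and Anderson motives in terms of local shtukas*, arXiv:1304.6851.

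[HJ] U. Hartl, A.-K. Juschka, *Pink's theory of Hodge structures and the Hodge conjecture over function fields*, arXiv:1607.01412.

[LP] M. Larsen, R. Pink, *Finite subgroups of algebraic groups*, J. Amer. Math. Soc. 24 (2011).

[Ma] A. Maurischat, *Anderson $t$-modules with thin $t$-adic Galois representations*, arXiv:1907.05144.

[MN] A. Maurischat, C. Namoijam, *Algebraic independence of periods of Anderson modules and their hyperderivatives*, arXiv:2609.24699.

[P1] R. Pink, *The Mumford–Tate conjecture for Drinfeld-modules*, Publ. RIMS 33 (1997).

[P2] R. Pink, *Compact subgroups of linear algebraic groups*, J. Algebra 206 (1998).

[P3] R. Pink, *Strong approximation for Zariski dense subgroups over arbitrary global fields*, Comment. Math. Helv. 75 (2000).

[P4] R. Pink, *The isogeny conjecture for $A$-motives*, Invent. Math. 189 (2012).

[PR] R. Pink, E. Rütsche, *Adelic openness for Drinfeld modules in generic characteristic*, J. Number Theory 129 (2009).

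[Sb] R. Steinberg, *Representations of algebraic groups*, Nagoya Math. J. 22 (1963).

[Se] J.-P. Serre, *Propriétés conjecturales des groupes de Galois motiviques et des représentations $\ell$-adiques*, Proc. Sympos. Pure Math. 55.1 (1994).

[St] N. Stalder, *The semisimplicity conjecture for $A$-motives*, Compos. Math. 146 (2010); arXiv:0809.0224.

[W] J.-P. Wintenberger, *Relèvement selon une isogénie de systèmes de représentations $\ell$-adiques associés aux motifs*, Invent. Math. 120 (1995).
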